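\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\A}{\mathbf A}
\newcommand{\G}{\tilde G}
\newcommand{\ppi}{{\tilde\pi}}
\newcommand{\dd}{\mathbf d}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\bs}{\backslash}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Products of Fourier coefficients]{Products of Fourier coefficients of half integral weight forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Waldspurger's formula determines the Fourier coefficients of a half integral weight eigenform only up to sign. We prove a law for the coefficients themselves. Over any number field, take $n$ cuspidal representations of $\widetilde{SL}_2$ with distinct cuspidal Shimura lifts. The termwise product of their square free Fourier coefficients, unless it vanishes identically, is the sequence of Whittaker coefficients of one cuspidal representation of $\widetilde{Sp}_{2n}$. The proof identifies a Whittaker coefficient of a residual Eisenstein series with a Poincar\'e series.
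\end{abstract}
\maketitle

\section{Introduction}

Let $\ppi$ be a cuspidal representation of $\widetilde{SL}_2$ with cuspidal Shimura lift $\pi$. By Waldspurger \cite{w1}, and by Baruch and Mao \cite{bm} over totally real fields, the $D$-th Fourier coefficient $c_\ppi(D)$ is a square root of $L(\pi\otimes\chi_D,1/2)$, up to factors coming from finitely many places. Lapid and Mao \cite{lm1}, \cite{lm2} carried this to $\widetilde{Sp}_{2n}$. There the $D$-th Whittaker coefficient $c_\sigma(D)$ of a representation $\sigma$ takes the role of $c_\ppi(D)$, and the transfer $\Pi$ of $\sigma$ to $GL_{2n}$ takes the role of $\pi$.

Thus a metaplectic form selects a square root of each of infinitely many central values, and these formulas do not say which one. In this paper we show that the selections made on groups of different rank are compatible. If $\Pi=\pi_1\boxplus\cdots\boxplus\pi_n$, then
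\begin{equation}\label{E:intro}
c_\sigma(D)=c_{\ppi_1}(D)\cdots c_{\ppi_n}(D),
\end{equation}
with no squares and no absolute values. The central value formulas predict (\ref{E:intro}) only up to an unknown sign for every $D$.

\subsection{An explicit version}

Over $\mathbb Q$ the result takes the following form (Theorem~\ref{T:Q}).

\begin{quote}
For $1\le i\le n$ let $g_i=\sum b_i(D)e^{2\pi iDz}$ be a Hecke eigenform in the Kohnen space of level $4$ and weight $k_i+1/2$, with $k_i$ even. Assume that the Shimura lifts are distinct, and that $b_1(D_0)\cdots b_n(D_0)\ne0$ for some square free $D_0$. Then there are a cusp form $\Phi$ on $\widetilde{Sp}_{2n}$, a power $M$ of $2$, and a nonzero function $\Lambda$ on $\widetilde{Sp}_{2n}(\mathbb R)$, such that the $D$-th Whittaker coefficient of $\Phi$ is
$$W^D_\Phi(g)=b_1(D)\cdots b_n(D)\,D^{-n^2/4-(k_1+\cdots+k_n)/2}\,\Lambda\big(t_n(\sqrt D)g\big)$$
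for all positive square free $D\equiv D_0 \bmod M$. Here $t_n(y)=\mathrm{diag}(y1_n,y^{-1}1_n)$.
\end{quote}

The archimedean function $\Lambda$ is the same for all $D$. Once it is split off, the Whittaker coefficients of $\Phi$ are algebraic integers whenever the $b_i(D)$ are, although $\Phi$ is not holomorphic for $n>1$.

\subsection{The adelic version}

We multiply by one half integral weight form at a time (Theorem~\ref{T:main}). To $\ppi$ we attach residual Eisenstein series $E$ on $\widetilde{Sp}_{4m+2}$, and restrict them to $\widetilde{Sp}_{2m+2}\times\widetilde{Sp}_{2m}$. The central point (Proposition~\ref{P:global} and Lemmas~\ref{L:coef} and \ref{L:support}) is an identity of the shape
$$\text{$D$-th Whittaker coefficient of $E(\,\cdot\,,g)$}\;=\;c_\ppi(D)\times\text{$D$-th Poincar\'e series at $g$}.$$
The function $E$ does not depend on $D$. Integration against $E$ is therefore a single operator that multiplies the $D$-th coefficient of a cusp form by $c_\ppi(D)$, for all square free $D$ at once.

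\subsection{Relation with earlier work}

The integral operator is not new. It is a case of Ginzburg's endoscopic lifting \cite{gi}, and it is the residual analogue of the Miyawaki lifting of Ikeda \cite{ik} and Atobe \cite{at}. Ginzburg unfolds a Whittaker coefficient of his lifts in order to show that they are generic, and \S\ref{S:global} uses the same principle. What we add is the comparison of all square classes $D$, with the metaplectic signs kept. We have not found (\ref{E:intro}) in the literature.

For $n=2$ a close relative is known. B\"ocherer and Schulze-Pillot \cite{bs} express class sums of Fourier coefficients of a Yoshida lift as products of two coefficients of weight $3/2$, and Furusawa \cite{fu} relates Bessel periods of this type to metaplectic Whittaker coefficients. The expectation that the square roots are multiplicative comes from the geometric theory, where they are described by spinor modules; see \cite{ly}.

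One may view Waldspurger's formula as the diagonal case $n=2$, $\ppi_1=\ppi_2$, of (\ref{E:intro}). The form with parameter $\pi\boxplus\pi$ is then an Eisenstein series, whose $D$-th Whittaker coefficient is proportional to $L(\pi\otimes\chi_D,1/2)$ by \cite{bfh}. We do not treat this case, and our proofs use no central value formula.

\subsection{What is not proved}

The main open problem in \cite{bm} is the Ramanujan conjecture in half integral weight, or equivalently the Lindel\"of hypothesis for quadratic twists. We obtain no new bound towards it. We assume that the product of the coefficients is nonzero for one $D$. Finally, all summands of $\Pi$ except one must have degree two. This allows every decomposition of $2n=4$ or $6$, but not $8=4+4$.

\medskip
{\bf Structure of the paper}:

The Fourier coefficients are defined in \S\ref{S:def}, and the residual representation is studied in \S\ref{S:res}. The main results are stated in \S\ref{S:main}. We prove the global identity in \S\ref{S:global}, treat the local questions in \S\ref{S:local}, and combine the two in \S\ref{S:proof}. The translation to classical forms is in \S\ref{S:Q}.

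\medskip
{\bf Notations and background}:

Let $F$ be a number field with adele ring $\A$, and let $\psi$ be a nontrivial character of $\A/F$. For an algebraic group $H$ we put $[H]=H(F)\bs H(\A)$. This quotient has volume $1$ when $H$ is unipotent. We fix a finite set $S$ of places containing the archimedean places, the even places, and those at which $\psi$ or one of the given representations is ramified. We put $F_S=\prod_{v\in S}F_v$ and $|a|=\prod_{v\in S}|a|_v$.

For a symplectic space $V$ let $G(V)=Sp(V)$, and let $\G(V)$ be its metaplectic double cover. We write $G_n$ and $\G_n$ when $V$ has a given symplectic basis $v_1,\dots,v_n,v_1^*,\dots,v_n^*$, with $\langle v_i,v_i^*\rangle=1$. The cover splits uniquely over the rational points, over unipotent subgroups, and over $K_v=G_n(\mathcal O_v)$ for $v\notin S$. Put $K^S=\prod_{v\notin S}K_v$. All representations of $\G_n$ are genuine, and all vectors are smooth.

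For $v,w\in V$ let $v\cdot w$ be the endomorphism $z\mapsto\langle w,z\rangle v+\langle v,z\rangle w$. This identifies $\mathrm{Sym}^2V$ with $\mathfrak{sp}(V)$. If $\langle v,w\rangle=0$, then $n(v,w)=1+v\cdot w$ lies in $G(V)$. For fixed $v\ne0$ these elements form a Heisenberg group, whose center consists of the $n(v,sv/2)$.

Let $U$ be the maximal unipotent subgroup attached to $v_1,\dots,v_n$. For $u\in U$ and $i<n$, let $u_i$ be the coefficient of $v_i$ in $uv_{i+1}$. Let $u_n$ be the coefficient of $v_n$ in $uv_n^*$. For $D\in F^*$ we set
$$\psi_D(u)=\psi(u_1+\cdots+u_{n-1}+Du_n),\qquad W^D_\phi(g)=\int_{[U]}\phi(ug)\psi_D(u)^{-1}du.$$

In the Schr\"odinger model of the Weil representation attached to $\psi$, the inverse image of the Siegel Levi subgroup acts on evaluation at $0$ by $\gamma_V|\det|^{1/2}$. Here $\gamma_V$ is a genuine character of order dividing $4$. It is multiplicative in orthogonal sums. If $V^-$ is $V$ with the opposite form, then $\G(V^-)=\G(V)$ and $\gamma_{V^-}=\gamma_V^{-1}$.

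Unramified principal series are induced from $\gamma_V\cdot(\mu_1\otimes\cdots\otimes\mu_n)$, and the Satake parameter is the multiset $\{\mu_i^{\pm1}\}$. We write $\HH_v$ for the spherical Hecke algebra. The following results will be used.
\begin{enumerate}
\item[(A)] Every irreducible cuspidal representation of $\G_n(\A)$ has a {\em transfer}, that is, an isobaric representation of $GL_{2n}(\A)$ with the same Satake parameters at almost all places \cite[Theorem 1.1]{gai}.
\item[(B)] The cuspidal summands of an isobaric representation, with their multiplicities, are determined by almost all Satake parameters \cite{js}.
\item[(C)] Let $\ppi$ be an irreducible cuspidal representation of $\G_1(\A)$ orthogonal to the theta series of one variable. Its transfer $\pi$, the Shimura lift, is cuspidal with trivial central character. If $\ppi_v$ is unramified, then so is $\pi_v$, with the same parameter. Each $\pi_v$ and each $\ppi_v$ is tempered, or is a principal series with exponent less than $1/2$ \cite{w2}.
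\end{enumerate}
The symbols $\ppi$ and $\pi$ always have the meaning given in (C).

\section{Definition of the Fourier coefficients}\label{S:def}

The constants of \cite{bm} are normalized by Hermitian norms, which loses their phases. We keep the phases by comparing only those $D$ that lie in one square class of $F_S^*$.

Fix $\eta\in F_S^*$. Let $\DD$ be the set of pairs $\dd=(D,a)\in F^*\times F_S^*$ such that
$$\mathrm{ord}_vD\in\{0,1\}\ \text{ for all } v\notin S,\qquad Da^2=\eta\ \text{ in }F_S.$$
Put $t_1(a)=(\mathrm{diag}(a,a^{-1}),1)\in\G_1(F_S)$. Let $t_n(a)$ be the image of $(t_1(a),\dots,t_1(a))$ under $\G_1\times\cdots\times\G_1\to\G_n$. With $\gamma(a)=\gamma_{F^2}(t_1(a))$ we have
\begin{equation}\label{E:gamma}
\gamma_V(t_n(a))=\gamma(a)^n .
\end{equation}
The modulus character of the Borel subgroup has the value $|a|^{n(n+1)}$ at $t_n(a)$. For a $K^S$-invariant automorphic function $\phi$ put
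$$W^\dd_\phi(g)=|a|^{-n(n+1)/2}\,W^D_\phi(t_n(a)g),\qquad g\in\G_n(F_S).$$
For every $\dd\in\DD$ this function transforms under $U(F_S)$ by the same character $\psi_\eta$.

\begin{definition}\label{D:coef}
Let $\sigma$ be an irreducible cuspidal representation of $\G_n(\A)$, unramified outside $S$. We say that $\sigma$ {\em has Fourier coefficients} $c_\sigma:\DD\to\mathbb C$ if $c_\sigma\ne0$, and there is a nonzero linear map $\phi\mapsto\Lambda_\phi$ from $\sigma^{K^S}$ to functions on $\G_n(F_S)$ such that
\begin{equation}\label{E:coef}
W^\dd_\phi=c_\sigma(\dd)\,\Lambda_\phi\qquad\text{for all }\dd\in\DD,\ \phi\in\sigma^{K^S}.
\end{equation}
\end{definition}

The function $c_\sigma$ is unique up to one scalar. Hence the ratios $c_\sigma(\dd)/c_\sigma(\dd')$ are well defined complex numbers. By the uniqueness of local Whittaker functionals, $c_\sigma$ exists as soon as some $W^\dd_\phi$ is nonzero. We need this only for $n=1$; in higher rank (\ref{E:coef}) will come out of the construction.

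For $n=1$, the constant $d_\ppi(S,\psi^D)$ of \cite{bm} is a fixed multiple of $|a|\,|c_\ppi(\dd)|$. So for $F$ totally real and $D$ a square free integer, the formula of \cite{bm} says that $|c_\ppi(\dd)|^2$ is a fixed multiple of $L^S(\pi\otimes\chi_D,1/2)$.

\section{Results on a residual representation}\label{S:res}

Let $m\ge1$ and $N=2m+1$, and let $V$ have symplectic basis $w_1,\dots,w_N,w_1^*,\dots,w_N^*$. Put $I_i=\mathrm{span}(w_1,\dots,w_{2i})$. Let $P$ be the stabilizer of $I_1\subset\cdots\subset I_m$, with Levi subgroup $M=GL_2^m\times SL_2$. For $\mathbf s\in\mathbb C^m$ consider the cuspidal representation
$$\rho(\mathbf s)=\gamma_V\cdot\big(\pi|\det|^{s_1}\otimes\cdots\otimes\pi|\det|^{s_m}\big)\otimes\ppi$$
of $\tilde M(\A)$, and put $\mathbf s_0=(m,m-1,\dots,1)$.

For $v\notin S$ let $\{\mu_v^{\pm1}\}$ be the Satake parameter of $\ppi_v$. Let $I(\mu_v)$ be the representation of $\G_N(F_v)$ obtained by normalized induction from the character $\gamma_V\cdot\mu_v\circ\det$ of the Siegel parabolic subgroup.

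\begin{proposition}\label{P:res}
There is a space $\EE$ of smooth genuine functions of uniform moderate growth on $G_N(F)\bs\G_N(\A)$, stable under right translation, with the following properties.
\begin{enumerate}
\item The constant term $E_P$ of each $E\in\EE$ lies in $\mathrm{Ind}_P\,\rho(-\mathbf s_0)$.
\item $E_P\neq0$ for some $E\in\EE^{K^S}$.
\item For $v\notin S$, the $\G_N(F_v)$-module $\EE$ is a sum of copies of the unramified constituent of $I(\mu_v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The construction is standard. Let $E(f,\mathbf s)$ be the Eisenstein series attached to a $K$-finite section $f$ of $\mathrm{Ind}_P\,\rho(\mathbf s)$, spherical outside some $S'\supset S$. Its constant term along $P$ is $\sum_wM(w,\mathbf s)f$. This determines the series and its singularities \cite[I.4.10, IV.1]{mw}.

By the Gindikin--Karpelevich formula \cite{sz}, $M(w,\mathbf s)$ is the product of the local operators at $S'$ and of one scalar for each positive root of $P$ inverted by $w$. The scalars are
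$$\frac{L^{S'}(s_i\pm s_j,\pi\times\pi)}{L^{S'}(s_i\pm s_j+1,\pi\times\pi)}\quad(i<j),\qquad
\frac{L^{S'}(s_i,\pi\times\pi)\,L^{S'}(2s_i,\pi,\mathrm{Sym}^2)}{L^{S'}(s_i+1,\pi\times\pi)\,L^{S'}(2s_i+1,\pi,\mathrm{Sym}^2)}.$$
At $\mathbf s_0$ the scalars of the simple roots have simple poles, along $s_i-s_{i+1}=1$ and $s_m=1$. The others are finite and nonzero. By (C), each local component of $\mathrm{Ind}_P\,\rho(\mathbf s_0)$ is a standard module. So the local operators are holomorphic and nonzero at $\mathbf s_0$.

It follows that $(s_m-1)\prod_{i<m}(s_i-s_{i+1}-1)E(f,\mathbf s)$ is holomorphic at $\mathbf s_0$. Let $\EE$ be the span of the right translates of its values there. Only the long element $w_0$ inverts all simple roots. Hence the constant term of such a value is a nonzero multiple of $\otimes_{v\in S'}M_v(w_0,\mathbf s_0)f_v$, tensored with the spherical vector outside $S'$. This gives (1), and (2) follows on taking $S'=S$.

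For $v\notin S$ the image of $M_v(w_0,\mathbf s_0)$ is the irreducible Langlands quotient \cite{bj}. It is unramified, and its Satake parameter consists of the $\mu_v^{\pm1}|\cdot|^j$ with $|j|\le m$. This is also the parameter of $I(\mu_v)$, which proves (3).
\end{proof}

Let $U_V$ be the maximal unipotent subgroup attached to $w_1,\dots,w_N$. We use its degenerate character
$$\psi^0_D(u)=\psi(u_1+u_3+\cdots+u_{2m-1}+Du_{2m+1}).$$
For $0\le i\le m$ let $N_i\subset U_V$ be the unipotent radical of the stabilizer of the full flag defined by $w_1,\dots,w_{2i}$. Put
$$E_i(g)=\int_{[N_i]}E(ug)\psi^0_D(u)^{-1}du,\qquad E^D(g)=\int_{[U_V]}E(ug)\psi^0_D(u)^{-1}du .$$
Then $E_0=E$, and the $E_i$ do not depend on $D$.

For $a\in F_S^*$ let $\tau(a)$ be the lift of $\mathrm{diag}(a1_N,a^{-1}1_N)$ with $\gamma_V(\tau(a))=\gamma(a)$.

\begin{lemma}\label{L:coef}
Suppose that $\ppi$ has Fourier coefficients $c_\ppi$. For each $E\in\EE^{K^S}$ there is a function $\Lambda_E$ on $\G_N(F_S)$ such that
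\begin{equation}\label{E:Ecoef}
E^D(\tau(a)g)=|a|^{(m+1)^2}c_\ppi(\dd)\,\Lambda_E(g)\qquad\text{for all }\dd=(D,a)\in\DD.
\end{equation}
Moreover $\Lambda_E\ne0$ for some $E$.
\end{lemma}

\begin{proof}
The function $E_m$ is obtained from $E_P$ by taking Whittaker coefficients on the $m$ factors $GL_2$. So for $g\in\G_N(F_S)$, the function $\varphi_g(g')=E_m(g'g)$ on the factor $\G_1(\A)$ of $\tilde M(\A)$ lies in $\ppi^{K^S}$. We have $E^D(g'g)=W^D_{\varphi_g}(g')$.

Write $\tau(a)=z\,t_1(a)$. Then $z$ lifts the scalar $a$ in $GL_2^m$, and $\gamma_V(z)=1$. The central character of $\pi$ is trivial. Hence left translation by $z$ multiplies $E_m$ by
$$\delta_P^{1/2}(z)\prod_{j=1}^m|a|^{-2j}=|a|^{N(N+1)/2-1-m(m+1)}=|a|^{(m+1)^2-1}.$$
Also $W^D_{\varphi_g}(t_1(a))=|a|\,c_\ppi(\dd)\Lambda_{\varphi_g}(1)$. This gives (\ref{E:Ecoef}) with $\Lambda_E(g)=\Lambda_{\varphi_g}(1)$.

By Proposition~\ref{P:res}(2), the restrictions of the functions $\delta_P^{-1/2}E_P$ to $\tilde M(\A)$ form a nonzero $\tilde M(F_S)$-stable space of vectors of $\rho(-\mathbf s_0)$ that are spherical outside $S$. By irreducibility this space is dense among such vectors. The Whittaker functional of $\pi$ is nonzero on vectors spherical outside $S$, and so is $\varphi\mapsto\Lambda_\varphi(1)$ on $\ppi$. Hence $\Lambda_E(1)\neq0$ for some $E$.
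\end{proof}

The next lemma expresses that $\EE$ is a small representation. Let $0\le i<m$, and put $e=w_{2i+1}$ and $I'=I_i+Fe$. The elements $n(e,w)$, with $w\in I'^\perp$ taken modulo $I_i$, give a Heisenberg subgroup $H$ of $Sp(I_i^\perp/I_i)$. For $\xi\in I'^\perp(F)$ put
$$E_{i,\xi}(g)=\int_{[H]}E_i(n(e,w)g)\,\psi(-\langle w,\xi\rangle)\,dw .$$

\begin{lemma}\label{L:small}
Suppose $\xi\notin I'$, and put $I''=I'+F\xi$. Then $E_{i,\xi}$ is left invariant under $n(\xi,w)$ for all $w\in I''^\perp(\A)$. In particular $E_{i,w_{2i+2}}=E_{i+1}$.
\end{lemma}

\begin{proof}
Put
$$\mathfrak r_1=I_i\cdot I_i^\perp+e\cdot I'^\perp,\qquad \mathfrak r_2=\mathfrak r_1+F\,\xi\cdot\xi,\qquad \mathfrak r_3=\mathfrak r_1+\xi\cdot I''^\perp .$$
These are the Lie algebras of unipotent groups $R_1\subset R_2\subset R_3$, with $R_2/R_1$ and $R_3/R_2$ abelian. The function $E_{i,\xi}$ transforms under $R_1(\A)$ by the character $\psi\circ\ell\circ\log$, where
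\begin{equation}\label{E:ell}
\ell(I_i\cdot I_i^\perp)=0,\qquad \ell(e\cdot w)=\langle w,\xi\rangle\quad(w\in I'^\perp).
\end{equation}
This character is fixed by $R_3$.

Expand $E_{i,\xi}$ in a Fourier series along $R_2/R_1$, and then expand the constant term along $R_3/R_2$. A nonconstant term in either expansion is a functional on $\EE$, equivariant for a character $\psi\circ\ell\circ\log$ of $R_k(\A)$ with $k=2$ or $3$. Here $\ell$ satisfies (\ref{E:ell}), and $\ell(\xi\cdot w)\ne0$ for some $w\in I''^\perp$. We must show that such a functional is zero.

Fix $v\notin S$. By Proposition~\ref{P:res}(3) and the exactness of twisted Jacquet functors, it suffices to show that $I(\mu_v)$ has no such functional. This representation is realized on the variety of Lagrangian subspaces $L$, and the stabilizer of $L$ has Lie algebra $L\cdot V$. The inducing character is trivial on unipotent subgroups. So by \cite[6.9]{bz}, a nonzero functional can exist only if $\ell$ vanishes on $\mathfrak r_k\cap L\cdot V$ for some Lagrangian $L$ over $F_v$.

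In that case $\ell$ extends to a linear form on $\mathrm{Sym}^2(V/L)$. Thus $\ell(x\cdot w)=\langle w,Bx\rangle$ for an endomorphism $B$ with $BL=0$ and $BV\subset L$. In particular $B^2=0$. By (\ref{E:ell}) we have $BI_i\subset I_i$ and $Be\in\xi+I'$. Applying $B$ to the second relation gives $B\xi\in BI'\subset I''$. Therefore $\ell(\xi\cdot w)=\langle w,B\xi\rangle=0$ for all $w\in I''^\perp$, a contradiction.

For $\xi=w_{2i+2}$, the group $N_{i+1}$ is generated by $N_i$, the $n(e,w)$ and the $n(\xi,w)$. The character $\psi_D^0$ is trivial on the last of these. This gives the second assertion.
\end{proof}

\section{Statement of the main results}\label{S:main}

\subsection{Multiplication by one half integral weight form}

\begin{theorem}\label{T:main}
Let $\sigma$ be an irreducible cuspidal representation of $\G_m(\A)$ whose transfer $\Pi$ is an isobaric sum of distinct self-dual cuspidal representations. Let $\ppi$ be as in {\rm(C)}, and assume that $\pi$ is not a summand of $\Pi$. Suppose that $\sigma$ and $\ppi$ have Fourier coefficients $c_\sigma$ and $c_\ppi$ on $\DD$, and that $c_\sigma c_\ppi$ is not identically zero.

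Then there is an irreducible cuspidal representation $\sigma^+$ of $\G_{m+1}(\A)$, unramified outside $S$ and with transfer $\Pi\boxplus\pi$, that has Fourier coefficients
\begin{equation}\label{E:main}
c_{\sigma^+}(\dd)=c_\sigma(\dd)\,c_\ppi(\dd),\qquad\dd\in\DD.
\end{equation}
\end{theorem}

\subsection{Products of $n$ forms}

\begin{theorem}\label{T:product}
Let $\ppi_1,\dots,\ppi_n$ be as in {\rm(C)}, with distinct Shimura lifts $\pi_1,\dots,\pi_n$. Suppose that they have Fourier coefficients on $\DD$ whose product is not identically zero. Then there is an irreducible cuspidal representation $\sigma$ of $\G_n(\A)$, unramified outside $S$ and with transfer $\pi_1\boxplus\cdots\boxplus\pi_n$, that has Fourier coefficients
$$c_\sigma(\dd)=c_{\ppi_1}(\dd)\cdots c_{\ppi_n}(\dd),\qquad\dd\in\DD.$$
\end{theorem}

\begin{remark}
1. There is no condition on the field, the ramification or the archimedean components. In particular Maass forms and Hilbert modular forms are included.

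2. By the theory of descent \cite{grs}, a $\psi_D$-generic cuspidal representation with such a transfer is unique. So $\sigma$ is the representation to which the formula of Lapid and Mao refers. We will not use this.
\end{remark}

\section{A global identity}\label{S:global}

Let $X$ and $Y$ have symplectic bases $x_i,x_i^*$ $(i\le m)$ and $y_i,y_i^*$ $(i\le m+1)$. Let $U_X$ and $U_Y$ be the corresponding maximal unipotent subgroups. We apply \S\ref{S:res} to $V=Y\oplus X^-$, with
$$w_{2i-1}=y_i\quad(1\le i\le m+1),\qquad w_{2i}=y_{i+1}-x_i\quad(1\le i\le m).$$
The dual vectors $w_i^*$ are taken in the span of the $y_i^*$ and $x_i^*$. This change of basis is unimodular over $\mathbb Z$, so it does not alter $K_v$. We write $(h,g)$ for the image of a pair under $\G(Y)\times\G(X)\to\G(V)$.

Since $x_i=w_{2i+1}-w_{2i}$, the group $U_Y\times U_X$ is contained in $U_V$. Evaluating on the simple root subgroups gives
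\begin{equation}\label{E:restrict}
\psi_D^0|_{U_Y}=\psi_D,\qquad\psi_D^0|_{U_X}=\psi_D^{-1}.
\end{equation}
For the long root of $X$ one uses that $x_m\equiv w_N$ modulo $I_m$, and that $X^-$ carries the opposite form.

By (\ref{E:gamma}), the character $\gamma_V$ has the value $\gamma(a)^{m+1}\gamma(a)^{-m}$ at $(t_{m+1}(a),t_m(a))$. Thus in $\G(V)$ we have
\begin{equation}\label{E:sign}
(t_{m+1}(a),t_m(a))=\tau(a).
\end{equation}

\begin{proposition}\label{P:global}
For $E\in\EE$ and $D\in F^*$,
\begin{equation}\label{E:global}
\int_{[U_Y]}E(uh,g)\psi_D(u)^{-1}du=\sum_{\alpha\in U_X(F)\bs G(X)(F)}E^D(h,\alpha g).
\end{equation}
The right side is the iterated sum described in the proof.
\end{proposition}

\begin{proof}
Let $X_i$ be the span of the $x_l,x_l^*$ with $l>i$, and define $Y_i$ in the same way. Put $U_i=U_Y\cap G(Y_i)$. Then $U_i=H_i\rtimes U_{i+1}$, where $H_i$ consists of the $n(y_{i+1},w)$ with $w\in Fy_{i+1}+Y_{i+1}$. The groups $U_i$ and $G(X_i)$ fix $I_i$ pointwise, so $E_i$ is left invariant under their rational points. For $p\in\G(V)(\A)$ define
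$$J_i(p)=\int_{[U_i]}E_i(up)\psi_D(u)^{-1}du,\qquad 0\le i\le m.$$
Then $J_0(h,g)$ is the left side of (\ref{E:global}), and $J_m=E^D$.

Let $i<m$. In the notation of Lemma~\ref{L:small} we have $e=y_{i+1}$ and
$$I'=\mathrm{span}(y_1,\dots,y_{i+1},x_1,\dots,x_i),\qquad I'^\perp/I'=Y_{i+1}\oplus X_i^- .$$
The group $H_i$ contains the center of $H$, and $\psi_D(n(e,w))=\psi(\langle w,y_{i+2}\rangle)$ on $H_i$. Fourier expansion along the remaining directions $X_i$ of $H$ gives
$$\int_{[H_i]}E_i(up)\psi_D(u)^{-1}du=\sum_{x\in X_i(F)}E_{i,\,y_{i+2}-x}(p).$$
The series converges absolutely and locally uniformly. We integrate it term by term over $[U_{i+1}]$ against $\psi_D^{-1}$.

By Lemma~\ref{L:small}, the term $x=0$ is left invariant under $H_{i+1}(\A)$. The character $\psi_D$ is nontrivial on this group, so the term contributes nothing.

The group $G(X_i)(F)$ is transitive on the nonzero vectors of $X_i(F)$. If $x=\alpha^{-1}x_{i+1}$, then by Lemma~\ref{L:small}
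$$E_{i,\,y_{i+2}-x}(p)=E_{i,w_{2i+2}}(\alpha p)=E_{i+1}(\alpha p).$$
As $\alpha$ commutes with $U_{i+1}$, we obtain
$$J_i(p)=\sum_{\alpha_i}J_{i+1}(\alpha_ip).$$
Here $\alpha_i$ runs over $G(X_i)(F)$, modulo the stabilizer of $x_{i+1}$ on the left. The products $\alpha_{m-1}\cdots\alpha_1\alpha_0$ form a set of representatives for $U_X(F)\bs G(X)(F)$.
\end{proof}

\section{The local integrals}\label{S:local}

Let $\sigma$ be an irreducible cuspidal representation of $\G(X)(\A)$, unramified outside $S$. For $E\in\EE$ and $\phi\in\sigma$ put
$$\theta(E,\phi)(h)=\int_{[G(X)]}E(h,g)\phi(g)\,dg .$$
The integrand is a product of two genuine functions of $g$, and $\phi$ is rapidly decreasing. So $\theta(E,\phi)$ is a smooth genuine function of uniform moderate growth on $G(Y)(F)\bs\G(Y)(\A)$.

\subsection{The support of $E^D$}

\begin{lemma}\label{L:support}
Let $E\in\EE$. Write $g=ubk$ by the Iwasawa decomposition of $G(X)(\A)$, with $bx_i=b_ix_i$.
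\begin{enumerate}
\item The function $|E^D(1,g)|$ has compact support in the finite part of $b$. It decreases faster than any power of the norm of the archimedean part of $b$.
\item Let $v\notin S$. If $E$ is $K_v$-invariant and $\mathrm{ord}_vD\in\{0,1\}$, then $E^D(1,g)=0$ unless $g_v\in U_X(F_v)K_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the $m$ simple root subgroups of $U_X$, together with the subgroup of elements $n(y_1,sx_1^*)$. The last one sends $w_2$ to $w_2-sw_1$ and fixes the other $w_l$. So it lies in $U_V$, and $\psi_D^0$ has the value $\psi(-s)$ on it. Each of these $m+1$ subgroups is normalized by $b$.

Let $E'$ be the right translate of $E$ by $k$. By (\ref{E:restrict}), right translation of $E'$ by these subgroups multiplies $E'^D(1,b)$ by $\psi(-s\chi)$, where $\chi$ runs through
\begin{equation}\label{E:chars}
b_1/b_2,\ \dots,\ b_{m-1}/b_m,\ \ Db_m^2,\ \ b_1^{-1}.
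\end{equation}

At a finite place the quantities (\ref{E:chars}) are therefore bounded on the support. This confines $b_v$ to a compact set. Under the hypotheses of (2), which hold at almost all places, they are integral. Then
$$1\le|b_1|_v\le\cdots\le|b_m|_v\le|D|_v^{-1/2}.$$
As $\mathrm{ord}_vD\le1$, all the $b_i$ are units at $v$.

At the archimedean places we differentiate instead. The product of $E'^D(1,b)$ with any monomial in (\ref{E:chars}) is the same coefficient of a derivative of $E'$. By uniform moderate growth it is bounded by a power of the norm of $b$, with an exponent independent of the monomial. Each $b_i^{\pm2}$ is such a monomial, up to a constant. This gives the rapid decrease.
\end{proof}

Part (2) is the only point at which $D$ has to be square free.

By part (1), $E^D(h,\cdot\,)$ is integrable over $U_X(\A)\bs G(X)(\A)$. So the sum in (\ref{E:global}) converges absolutely for almost all $g$, and it may be unfolded against the bounded function $\phi$. Now assume that $E$ and $\phi$ are $K^S$-invariant, that $h\in\G(Y)(F_S)$, and that $\mathrm{ord}_vD\in\{0,1\}$ for all $v\notin S$. Give $U_X(\mathcal O_v)\bs K_v$ volume $1$ for $v\notin S$. Then part (2) yields
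\begin{equation}\label{E:unfold}
W^D_{\theta(E,\phi)}(h)=\int_{U_X(F_S)\bs G(X)(F_S)}E^D(h,g)\,W^D_\phi(g)\,dg .
\end{equation}

\subsection{Nonvanishing}

\begin{lemma}\label{L:nonzero}
Suppose that $c_\sigma(\dd)c_\ppi(\dd)\ne0$, where $\dd=(D,a)$. Then $W^D_{\theta(E,\phi)}(1)\ne0$ for some $E\in\EE^{K^S}$ and $\phi\in\sigma^{K^S}$.
\end{lemma}

\begin{proof}
All groups in this proof are taken over $F_S$. Let $Q_i$ be the unimodular group generated by $U_X$ and $G(X_i)$, so that $Q_0=G(X)$ and $Q_m=U_X$. Put
$$Z_i(E,\phi)=\int_{U_X\bs Q_i}E^D(1,q)W^D_\phi(q)\,dq .$$
These integrals converge absolutely by Lemma~\ref{L:support}, and depend continuously on translations of $E$ and $\phi$. The form $Z_m(E,\phi)=E^D(1)W_\phi^D(1)$ is nonzero, by (\ref{E:coef}) and Lemma~\ref{L:coef}. By (\ref{E:unfold}) we must show that $Z_0\ne0$. It suffices to prove that $Z_i=0$ implies $Z_{i+1}=0$ for $i<m$.

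Let $x\in X_i$ and $q\in Q_i$, and let $\bar q$ be the image of $q$ in $G(X_i)$. The element $q\,n(y_{i+1},x)q^{-1}=n(y_{i+1},qx)$ lies in $U_V$. Its only coordinate that can be nonzero is $u_{2i+1}=\langle x,\bar q^{-1}x_{i+1}\rangle_X$. Hence
$$Z_i\big(n(y_{i+1},x)E,\phi\big)=\int_{Q_{i+1}\bs Q_i}\psi\big(\langle x,\bar q^{-1}x_{i+1}\rangle_X\big)\,Z_{i+1}(qE,q\phi)\,dq .$$
The map $q\mapsto\bar q^{-1}x_{i+1}$ identifies $Q_{i+1}\bs Q_i$ with an open dense subset of $X_i$. So the right side is the Fourier transform of an integrable function, which is continuous on that subset. If it vanishes for all $x$, then $Z_{i+1}(E,\phi)=0$.
\end{proof}

\subsection{Satake parameters}

For $v\notin S$ let $\mathfrak m_v$ be the maximal ideal of $\HH_v(Y)$ that belongs to the union of the Satake parameters of $\sigma_v$ and $\ppi_v$. The following lemma is the unramified Miyawaki correspondence; compare \cite{ik} and \cite{at}.

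\begin{lemma}\label{L:satake}
If $E$ and $\phi$ are $K^S$-invariant, then $\mathfrak m_v^{m+1}$ annihilates $\theta(E,\phi)$.
\end{lemma}

\begin{proof}
Define a homomorphism $\beta:\HH_v(Y)\to\HH_v(X)$ through the Satake isomorphism, as follows. For every unramified $\sigma'$, the element $\beta(T)$ acts on the contragredient of $\sigma'$ by the value of $T$ at the union of the parameter of $\sigma'$ with $\{\mu_v^{\pm1}\}$.

The group $G(Y)\times G(X)$ has $m+1$ orbits on the Lagrangian subspaces $L$ of $V$. They are indexed by $t=\dim(L\cap X)$. On the orbit $t$ we have $\dim(L\cap Y)=t+1$, and $L$ induces an isometry between the two residual symplectic spaces, of dimension $2(m-t)$. The unnormalized inducing character of $I(\mu_v)$ is $\gamma_V\mu_v|\det|^{m+1}$. So $I(\mu_v)$ has a filtration whose graded pieces are the normalized inductions of
$$\gamma_Y\,\mu_v|{\det}_{t+1}|^{t/2}\ \otimes\ \gamma_X^{-1}\mu_v|{\det}_t|^{(t+1)/2}\ \otimes\ C_c^\infty(\G_{m-t}),\qquad0\le t\le m.$$
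The last factor is the genuine regular representation, on which the two Hecke actions are contragredient to each other. The first factor contributes $\mu_v|\cdot|^j$ with $0\le j\le t$. The second contributes $\mu_v|\cdot|^j$ with $1\le j\le t$. Hence $T-\beta(T)$ kills the spherical vectors of every graded piece.

Any product of $m+1$ such operators therefore kills the vectors of $I(\mu_v)$ that are spherical for $\G(Y)\times\G(X)$. By Proposition~\ref{P:res}(3) it kills $E$. For $T\in\mathfrak m_v$ and any such spherical $E'\in\EE$ we have $\theta(\beta(T)E',\phi)=0$ and $\theta(TE',\phi)=T\theta(E',\phi)$. The lemma follows.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\begin{lemma}\label{L:cusp}
Under the hypotheses of Theorem~\ref{T:main}, the function $\theta=\theta(E,\phi)$ is cuspidal for all $K^S$-invariant $E$ and $\phi$.
\end{lemma}

\begin{proof}
Suppose not. Let $P'$ be minimal among the standard parabolic subgroups with $\theta_{P'}\ne0$, and let $M'$ be its Levi subgroup. Write $\tilde M'(\A)=A\times\tilde M'(\A)^1$, with $A\cong\mathbb R^l$ and $l\ge1$.

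After translating $\theta$ by an element of $\G(Y)(F_S)$, the restriction of $\delta_{P'}^{-1/2}\theta_{P'}$ to $\tilde M'(\A)$ is nonzero. It is cuspidal, and so it is rapidly decreasing on $\tilde M'(\A)^1$ \cite[I.2]{mw}. Let $f\ne0$ be its projection to the isotypic space of some irreducible cuspidal representation of $\tilde M'(\A)^1$.

The algebra $\HH_v(M')$ is finite over $\HH_v(Y)$. By Lemma~\ref{L:satake}, $f$ is killed by an ideal of finite codimension in it, for each $v\notin S$. The center of $\tilde M'(F_v)$ acts on $f$ by scalars times translations along a lattice in $A$. For two places of different residue characteristic, these lattices generate a dense subgroup of $A$. Hence the $A$-translates of $f$ span a finite dimensional space.

This space contains an eigenfunction of $A$. That eigenfunction generates a multiple of a cuspidal representation $\gamma_Y\cdot(\tau_1\otimes\cdots\otimes\tau_l)\otimes\sigma'$ of $\tilde M'(\A)$, and it is still killed by every $\mathfrak m_v^{m+1}$. Let $\Pi'$ be the transfer of $\sigma'$, given by (A). By (B),
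$$\Pi\boxplus\pi=\tau_1\boxplus\tau_1^\vee\boxplus\cdots\boxplus\tau_l\boxplus\tau_l^\vee\boxplus\Pi'.$$
All summands on the left are self-dual, so $\tau_1$ occurs twice. This contradicts the assumption that they are distinct.
\end{proof}

{\sc Proof of Theorem~\ref{T:main}}: Let $\Theta$ be the span of the $\theta(E,\phi)$ with $E\in\EE^{K^S}$ and $\phi\in\sigma^{K^S}$. It is stable under $\G(Y)(F_S)$. Put $c=c_\sigma c_\ppi$, and fix $\dd_0$ with $c(\dd_0)\ne0$.

Let $\dd=(D,a)\in\DD$. Apply (\ref{E:unfold}) at $t_{m+1}(a)h$, and replace $g$ by $t_m(a)g$. The measure changes by the factor $|a|^{-m(m+1)}$. By (\ref{E:sign}),
$$W^\dd_{\theta(E,\phi)}(h)=|a|^{-\frac{(m+1)(m+2)}2-m(m+1)}\int E^D\big(\tau(a)(h,g)\big)\,W^D_\phi(t_m(a)g)\,dg .$$
Now insert (\ref{E:Ecoef}) and (\ref{E:coef}). The total exponent of $|a|$ is
$$-\frac{(m+1)(m+2)}2-m(m+1)+(m+1)^2+\frac{m(m+1)}2=0 .$$
Therefore
\begin{equation}\label{E:final}
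W^\dd_{\theta(E,\phi)}(h)=c(\dd)\int_{U_X(F_S)\bs G(X)(F_S)}\Lambda_E(h,g)\,\Lambda_\phi(g)\,dg .
\end{equation}
The integral converges absolutely, as the case $\dd=\dd_0$ shows, and it does not depend on $\dd$. Consequently
\begin{equation}\label{E:relation}
c(\dd_0)\,W^\dd_\Phi=c(\dd)\,W^{\dd_0}_\Phi\qquad\text{for all }\Phi\in\Theta,\ \dd\in\DD .
\end{equation}
By Lemma~\ref{L:nonzero}, $W^{\dd_0}$ is not zero on $\Theta$.

By Lemma~\ref{L:cusp} the functions in $\Theta$ are cuspidal, hence rapidly decreasing. Let $\overline\Theta$ be the closure of $\Theta$ in the cuspidal $L^2$ space. The Hecke operators are normal, so Lemma~\ref{L:satake} shows that $\mathfrak m_v$ kills $\overline\Theta$ for all $v\notin S$. It follows that $\overline\Theta$ is a Hilbert sum of spaces $\sigma_j^{K^S}$, where each $\sigma_j$ is an irreducible cuspidal representation with transfer $\Pi\boxplus\pi$.

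For a test function $f$ on $\G(Y)(F_S)$, the functional $\Phi\mapsto W^\dd_{f*\Phi}(h)$ is continuous on $L^2$. Letting $f$ run through an approximate identity, we see that (\ref{E:relation}) holds for all smooth vectors of $\overline\Theta$. The same continuity shows that $W^{\dd_0}$ is nonzero on some $\sigma_j^{K^S}$. Take $\sigma^+=\sigma_j$ and $\Lambda_\Phi=c(\dd_0)^{-1}W^{\dd_0}_\Phi$. Then (\ref{E:relation}) is (\ref{E:main}). \qed

\medskip
{\sc Proof of Theorem~\ref{T:product}}: We use induction on $n$, starting from $\sigma=\ppi_1$. The $\pi_i$ are distinct, cuspidal and self-dual. No partial product of the $c_{\ppi_i}$ vanishes identically, since the full product does not. So Theorem~\ref{T:main} applies at every step. \qed

\section{Cusp forms over $\mathbb Q$}\label{S:Q}

Let $F=\mathbb Q$, and let $\psi$ be the standard character, with $\psi_\infty(x)=e^{2\pi ix}$. For $1\le i\le n$ let $g_i=\sum b_i(D)e^{2\pi iDz}$ be a cusp form of weight $k_i+1/2$ and level $4R$, orthogonal to the theta series of one variable. Let $\varphi_i$ be the associated function on $\G_1(\A)$, as in \cite[\S9]{bm}. For real $y>0$ and $D>0$,
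\begin{equation}\label{E:dict}
W^D_{\varphi_i}(t_1(y))=b_i(D)\,y^{k_i+1/2}e^{-2\pi Dy^2}.
\end{equation}
We assume that $\varphi_i$ generates an irreducible representation $\ppi_i$. This holds for Hecke eigenforms in the Kohnen space of level $4$.

\begin{theorem}\label{T:Q}
Suppose that the Shimura lifts $\pi_i$ are distinct, and that $b_1(D_0)\cdots b_n(D_0)\ne0$ for some square free $D_0>0$. Then there are a cusp form $\Phi$ on $\G_n(\A)$, a power $M$ of $2R$, and a nonzero function $\Lambda$ on $\G_n(\mathbb R)$, such that
$$W_\Phi^D(g)=b_1(D)\cdots b_n(D)\,D^{-n^2/4-(k_1+\cdots+k_n)/2}\,\Lambda\big(t_n(\sqrt D)g\big)$$
for all $g\in\G_n(\mathbb R)$ and all positive square free $D\equiv D_0\bmod M$. The form $\Phi$ lies in an irreducible representation with transfer $\pi_1\boxplus\cdots\boxplus\pi_n$.
\end{theorem}

\begin{proof}
Let $S$ consist of $\infty$ and the primes dividing $2R$. Take $\eta_\infty=1$, and $\eta_p=D_0$ for $p\mid2R$. For $D\equiv D_0$ modulo a high power of $2R$, let $a_\infty=D^{-1/2}$, and let $a_p$ be the square root of $D_0/D$ close to $1$. Then $\dd=(D,a)$ lies in $\DD$, we have $|a|=D^{-1/2}$, and the $t_1(a_p)$ fix every $\varphi_i$. By (\ref{E:dict}),
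$$W^\dd_{\varphi_i}(1)=e^{-2\pi}\,b_i(D)D^{1/4-k_i/2}.$$
As $b_i(D_0)\ne0$, we may normalize $c_{\ppi_i}$ so that $c_{\ppi_i}(\dd)=b_i(D)D^{1/4-k_i/2}$ for these $\dd$.

Let $\sigma$ be given by Theorem~\ref{T:product}. Choose $\Phi\in\sigma^{K^S}$ such that the restriction $\Lambda$ of $\Lambda_\Phi$ to $\G_n(\mathbb R)$ is nonzero. Take $M$ so large that the $t_n(a_p)$ fix $\Phi$ as well. Then (\ref{E:coef}) reads
$$W^D_\Phi\big(t_n(D^{-1/2})g\big)=D^{-n(n+1)/4}\prod_{i=1}^n\big(b_i(D)D^{1/4-k_i/2}\big)\,\Lambda(g).$$
Replacing $g$ by $t_n(\sqrt D)g$ gives the theorem.
\end{proof}

\begin{remark}
By Waldspurger's formula, the hypothesis on $D_0$ asks for one quadratic twist, in the appropriate local class, at which all $n$ central values are nonzero. For Kohnen eigenforms of level $4$ with even $k_i$, the preprint \cite{ji} shows that the untwisted central values are positive. Granting that result, one may take $D_0=1$ for any finite set of such forms with distinct Shimura lifts.
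\end{remark}

\begin{thebibliography}{BFH}

\bibitem[At]{at} H. Atobe, {\em A theory of Miyawaki liftings: the Hilbert--Siegel case}, Math. Ann. 376 (2020).

\bibitem[BJ]{bj} D. Ban and C. Jantzen, {\em The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. 48 (2013).

\bibitem[BM]{bm} E. M. Baruch and Z. Mao, {\em Central value of automorphic $L$-functions}, Geom. Funct. Anal. 17 (2007).

\bibitem[BZ]{bz} I. N. Bernstein and A. V. Zelevinsky, {\em Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[BS]{bs} S. B\"ocherer and R. Schulze-Pillot, {\em The Dirichlet series of Koecher and Maass and modular forms of weight $3/2$}, Math. Z. 209 (1992).

\bibitem[BFH]{bfh} D. Bump, S. Friedberg and J. Hoffstein, {\em $p$-adic Whittaker functions on the metaplectic group}, Duke Math. J. 63 (1991).

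\bibitem[Fu]{fu} M. Furusawa, {\em On the theta lift from $SO_{2n+1}$ to $\widetilde{Sp}_n$}, J. Reine Angew. Math. 466 (1995).

\bibitem[GI]{gai} W. T. Gan and A. Ichino, {\em The Shimura--Waldspurger correspondence for $Mp_{2n}$}, Ann. of Math. 188 (2018).

\bibitem[Gi]{gi} D. Ginzburg, {\em Endoscopic lifting in classical groups and poles of tensor $L$-functions}, Duke Math. J. 141 (2008).

\bibitem[GRS]{grs} D. Ginzburg, S. Rallis and D. Soudry, {\em The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[Ik]{ik} T. Ikeda, {\em Pullback of the lifting of elliptic cusp forms and Miyawaki's conjecture}, Duke Math. J. 131 (2006).

\bibitem[JS]{js} H. Jacquet and J. Shalika, {\em On Euler products and the classification of automorphic forms II}, Amer. J. Math. 103 (1981).

\bibitem[Ji]{ji} S. Jin, {\em Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.

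\bibitem[LM1]{lm1} E. Lapid and Z. Mao, {\em A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).

\bibitem[LM2]{lm2} E. Lapid and Z. Mao, {\em On an analogue of the Ichino--Ikeda conjecture for Whittaker coefficients on the metaplectic group}, Algebra Number Theory 11 (2017).

\bibitem[Ly]{ly} S. Lysenko, {\em Geometric Whittaker models and Eisenstein series for $Mp_2$}, preprint, 2012.

\bibitem[MW]{mw} C. M\oe glin and J.-L. Waldspurger, {\em Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[Sz]{sz} D. Szpruch, {\em The Langlands--Shahidi method for the metaplectic group and applications}, thesis, Tel Aviv University.

\bibitem[W1]{w1} J.-L. Waldspurger, {\em Sur les coefficients de Fourier des formes modulaires de poids demi-entier}, J. Math. Pures Appl. 60 (1981).

\bibitem[W2]{w2} J.-L. Waldspurger, {\em Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

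\end{thebibliography}
\end{document}
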